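\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\ddc}{dd^c}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\ho}{\hat\omega}
\newcommand{\cE}{\mathcal{E}}

\title{Deforming Cone Angles on K\"ahler klt Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that a weak conical K\"ahler metric of constant scalar curvature on a compact K\"ahler klt pair deforms to nearby cone angles and K\"ahler classes exactly when the log-Futaki invariant vanishes. The space and the divisor may be singular, the divisor need not be positive, and holomorphic vector fields are allowed. This contains the openness theorems of Donaldson and Yao for weak conical K\"ahler-Einstein metrics. We also prove that these metrics are the minimizers of the log-Mabuchi functional, that they are unique up to automorphisms, and that their existence is equivalent to coercivity. Along a simple normal crossing divisor on a manifold they are quasi-isometric to the model cone.
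\end{abstract}
\maketitle

\section{Introduction}

Donaldson \cite{Don} proved that the cone angle of a K\"ahler-Einstein metric along a smooth anticanonical divisor of a Fano manifold can be perturbed. Yao \cite{Yao} found a proof for \emph{weak} conical metrics which uses no linear theory on the singular space. He extended it to simple normal crossing divisors with pluri-anticanonical components and no tangential holomorphic vector fields.

In this paper we remove these hypotheses, and we replace the Einstein condition by constant scalar curvature (cscK). Let $X$ be a connected normal compact K\"ahler space of dimension $n$, and let $D_1,\dots,D_k$ be distinct prime divisors. For $\bb=(\beta_1,\dots,\beta_k)\in(0,1]^k$ put
$$D_\bb=\sum_i(1-\beta_i)D_i,\qquad X^\circ=X_{\rm reg}\setminus\bigcup_iD_i .$$
We call $\bb$ \emph{admissible} if $(X,D_\bb)$ is klt, and we write $G_\bb$ for the identity component of $\mathrm{Aut}(X,D_\bb)$. A \emph{weak conical cscK metric with angles $2\pi\bb$} is a cscK metric on $X^\circ$ with bounded potential whose volume form is comparable to an adapted measure of $(X,D_\bb)$; see Definition \ref{def:weak}.

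\begin{thm}\label{thm:open}
Let $\bb$ be admissible, and assume that $G_\bb$ preserves each $D_i$, which is automatic when all $\beta_i<1$. Suppose that a K\"ahler class $\alpha$ contains a weak conical cscK metric with angles $2\pi\bb$. Then for all $(\bb',\alpha')$ sufficiently close to $(\bb,\alpha)$, with $\bb'$ admissible, the following are equivalent:
\begin{enumerate}
\item $\alpha'$ contains a weak conical cscK metric with angles $2\pi\bb'$;
\item the log-Futaki invariant of $(\bb',\alpha')$ vanishes on the Lie algebra of $G_\bb$.
\end{enumerate}
The metrics can be chosen to converge to the given one in $C^\infty_{\rm loc}(X^\circ)$ as $(\bb',\alpha')\to(\bb,\alpha)$. They are K\"ahler-Einstein whenever $c_1(X,D_{\bb'})$ is a real multiple of $\alpha'$.
\end{thm}

Theorems 1.1 and 1.2 of \cite{Yao} are cases in which $X$ is a Fano manifold, $\alpha'=2\pi c_1(X)$ and $G_\bb$ is trivial. In general condition (2) is a real restriction: a sphere of constant curvature with two cone points has equal angles. The main step in the proof is the following theorem, where $k=0$ is allowed.

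\begin{thm}\label{thm:var}
Let $\bb\in(0,1)^k$ be admissible and let $\alpha$ be a K\"ahler class.
\begin{enumerate}
\item The weak conical cscK metrics in $\alpha$ are exactly the finite energy minimizers of the log-Mabuchi functional.
\item Any two of them differ by an element of $G_\bb$.
\item One exists if and only if the log-Mabuchi functional is coercive modulo $G_\bb$.
\end{enumerate}
\end{thm}

For K\"ahler-Einstein metrics on log Fano pairs with discrete automorphism group, openness is now understood through coercivity and uniform K-stability; see \cite{BBEGZ,Da,Fu}. For cscK metrics on a manifold without a divisor, Theorem \ref{thm:open} is due to LeBrun--Simanca \cite{LS}, and Theorem \ref{thm:var} to \cite{BB,DR,BDL,CC}. Zheng \cite{Zhe} treated a smooth divisor in a manifold, with openness when the automorphism group is discrete; see also \cite{AHZ}. Xiao \cite{Xi} proved that \emph{coercivity} is open in the angles for simple normal crossing divisors. On klt spaces without boundary, coercivity was shown to imply existence for smoothable spaces \cite{PTT}, for spaces with a resolution of Fano type \cite{BJT,PT}, and very recently for all polarized varieties by Liu \cite{Liu}. Liu's paper is the closest to ours. These results on singular spaces start from coercivity, whereas Theorem \ref{thm:open} starts from a metric. To our knowledge, uniqueness and the implication from existence to coercivity are new for cscK metrics even on projective klt varieties without boundary.

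The method has three parts. First, a truncation of the log-Mabuchi functional is convex and can be differentiated at a weak solution without any control of the metric near the singular set. It follows that every weak solution is a minimizer. Second, this fact bounds the entropy along a continuity path of smooth equations on a resolution, which we then solve by degree theory. Third, a geodesic consisting of minimizers is smooth on $X^\circ$, and this gives uniqueness. The deformation is then obtained by a contradiction argument at a fixed energy level, an idea taken from \cite{Yao}. The smooth equations and the path are those of \cite{Liu}, where the Schauder fixed point theorem is used, and the a priori estimates are adaptations of those of Chen--Cheng \cite{CC}. Degree arguments for related equations appear in \cite{Hi,Zha}.

Finally, in the log smooth case the metrics have the expected shape. For K\"ahler-Einstein metrics this is a theorem of Guenancia--P\u{a}un \cite{GP}.

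\begin{thm}\label{thm:snc}
If $X$ is smooth, $\sum_iD_i$ has simple normal crossings and $\bb\in(0,1)^k$, then every weak conical cscK metric is locally quasi-isometric to the flat model with angle $2\pi\beta_i$ along $D_i$.
\end{thm}

For other pairs we make no claim about the shape of the metric near $X\setminus X^\circ$.

\section{Setting Up the Continuity Path}\label{sec:setup}

We write $\ddc=\sqrt{-1}\partial\bar\partial$, $\Delta=\tr\ddc$ and $|\nabla f|^2=g^{i\bar j}f_if_{\bar j}$. Fix an admissible $\bb$ such that $G:=G_\bb$ preserves each $D_i$. Then $G_{\bb'}=G$ for $\bb'$ near $\bb$. Fix a K\"ahler form $\om\in\alpha$, and represent nearby classes by K\"ahler forms depending linearly on the class.

Take a $G$-equivariant resolution $Y\to X$ which is a composition of blow-ups and an isomorphism over $X^\circ$, such that $Z=Y\setminus X^\circ=\bigcup_jZ_j$ is a simple normal crossing divisor \cite{Wl}. We pull everything back to $Y$ without changing notation, so $\om$ is semipositive and big on $Y$. Let $s_j$ be a section defining $Z_j$. For suitable Hermitian metrics, with curvatures $\Theta_j$ and $|s_j|\le1$, and suitable $r_j>0$, there is a K\"ahler form $\om_Y$ with
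\begin{equation}\label{eq:rho}
\om+\ddc\rho\ge\om_Y,\qquad \rho:=\sum_jr_j\log|s_j|^2 .
\end{equation}
A smooth metric on $K_X+D_\bb$ defines an \emph{adapted measure} \cite{EGZ,BBEGZ}
$$\mu_\bb=e^{f_\bb}\prod_j|s_j|^{-2d_j}\,\om_Y^n,\qquad f_\bb\in C^\infty(Y),\quad d_j<1 .$$
Here $d_j\ge0$ unless $Z_j$ is exceptional. On $X^\circ$ the Ricci form of $\mu_\bb$ is the restriction of a smooth form $\theta_\bb\in2\pi c_1(X,D_\bb)$ on $X$, so $-C\om\le\theta_\bb\le C\om$. We choose $f_\bb$, $d_j$ and $\theta_\bb$ affine in $\bb$. Let $\mathcal U$ be a small compact neighborhood of $(\bb,\alpha)$ among admissible data. After shrinking $\om_Y$, (\ref{eq:rho}) holds throughout $\mathcal U$. Everything below applies to each member of $\mathcal U$.

\begin{defn}[Weak conical cscK metric]\label{def:weak}
A bounded $\om$-psh function $u$ is \emph{regular} if $\om_u=\om+\ddc u$ is a smooth K\"ahler metric on $X^\circ$ and $F=\log(\om_u^n/\mu_\bb)$ is bounded. If in addition $\om_u$ has constant scalar curvature on $X^\circ$, it is a \emph{weak conical cscK metric with angles $2\pi\bb$}.
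\end{defn}

The bound on $F$ is what records the angles. It holds for the weak conical K\"ahler-Einstein metrics of \cite{Yao,BBEGZ}, by their Monge-Amp\`ere equation. The next lemma replaces Stokes' theorem on $X^\circ$.

\begin{lem}\label{lem:stokes}
Let $u$ be regular, and let $f\in C^\infty(X^\circ)$ be bounded with $\Delta_uf\in L^1(\om_u^n)$.
\begin{enumerate}
\item We have $\int\Delta_uf\,\om_u^n=0$. If $\Delta_uf=0$, then $f$ is constant.
\item Let $q\in C^\infty(\mathbb R)$ satisfy $q=0$ on $(-\infty,-1]$ and $q'=1$ on $[1,\infty)$, and let $K\ge2+\sup|f|$. Then $\Delta_u\,q(f+a(\rho-u)+K)\to\Delta_uf$ in $L^1(\om_u^n)$ as $a\searrow0$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $y=f+a(\rho-u)+K$, which tends to $-\infty$ along $Z$. The form $\ddc\rho$ is bounded on $X^\circ$, so $\Delta_u(\rho-u)\in L^1(\om_u^n)$. Let $\chi$ be smooth, convex and zero near $-\infty$, with $\chi'$ bounded. Then $\chi(y)$ has compact support in $X^\circ$, and
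$$0\le\int\chi''(y)|\nabla y|^2\om_u^n=-\int\chi'(y)\Delta_uy\,\om_u^n\longrightarrow-\int\chi'(f+K)\Delta_uf\,\om_u^n .$$
Choose $\chi''\ge1$ on $[-1,1]$ and $\chi''=0$ on $[2,\infty)$. Applying the formula to $\pm f$ gives $\int\Delta_uf\,\om_u^n=0$. It then gives $\int_{\{|y|\le1\}}|\nabla y|^2\om_u^n\to0$, and (2) follows from $\Delta q(y)=q'\Delta y+q''|\nabla y|^2$. If $\Delta_uf=0$, choose instead $\chi''>0$ on the range of $f+K$. Fatou's lemma gives $\nabla f=0$.
\end{proof}

For a smooth closed real $(1,1)$-form $\theta$ on $Y$ put $\bar\theta=n[\theta][\om]^{n-1}/[\om]^n$. A \emph{$\theta$-solution} is a regular $u$ with
\begin{equation}\label{eq:sol}
\om_u^n=e^F\mu_\bb,\qquad\Delta_uF=\tr_u\theta-\bar\theta\qquad\text{on }X^\circ .
\end{equation}
By Lemma \ref{lem:stokes}, the weak conical cscK metrics are exactly the $\theta_\bb$-solutions. We call $\theta$ \emph{allowed} if $-\Lambda\om\le\theta\le\theta_\bb$ for some $\Lambda$. We always take $\Lambda\ge1$ so large that also $\theta_\bb\le\Lambda\om$.

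\begin{rmk}\label{rmk:KE}
If $\theta_\bb=\lambda\om+\ddc h$ and $u$ is a $\theta_\bb$-solution, then $F+\lambda u-h$ is bounded and harmonic, hence constant. Thus $\Ric\om_u=\lambda\om_u+2\pi[D_\bb]$.
\end{rmk}

For $\ep\in(0,1]$ put
$$\om_\ep=\om+\ep\om_Y,\qquad\mu_\ep=e^{f_\bb}\prod_j(|s_j|^2+\ep)^{-d_j}\om_Y^n .$$
The densities of $\mu_\ep$ are uniformly bounded in $L^p$ for some $p>1$. The smooth version of (\ref{eq:sol}) is
\begin{equation}\label{eq:smooth}
(\om_\ep+\ddc u)^n=e^F\mu_\ep,\qquad\Delta_uF=\tr_u\theta-\bar\theta,\qquad\sup u=0 .
\end{equation}
When we discuss this system, $\om_u$ and $\bar\theta$ refer to $\om_\ep$, and the \emph{entropy} of a solution is $\int Fe^F\mu_\ep$. For an allowed $\theta$, the continuity path $\star_{\ep,t}$ is (\ref{eq:smooth}) with $\theta$ replaced by
$$\theta_{\ep,t}=\begin{cases}-(1+t)\Lambda\om_\ep,&-1\le t\le0,\\ t\theta-(1-t)\Lambda\om_\ep,&\phantom{-}0\le t\le1.\end{cases}$$
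Since some $d_j$ may be negative, we have no convexity for these smooth problems, and we do not know that their linearizations are invertible.

\section{Solving $\star_{\ep,t}$ at $t=1$}

\subsection{Functionals}

Let $\cE^1$ be the space of $\om$-psh functions of finite energy. On it define
$$E(u)=\frac1{n+1}\sum_{i=0}^n\int u\,\om_u^i\wedge\om^{n-i},\qquad E^\theta(u)=\sum_{i=0}^{n-1}\int u\,\theta\wedge\om_u^i\wedge\om^{n-1-i},$$
$$J_\theta=E^\theta-\bar\theta E,\qquad J=J_\om,\qquad\Ent(u)=\int\log\frac{\om_u^n}{\mu_\bb}\,\om_u^n,\qquad M_\theta=\Ent-J_\theta,$$
and $I(u,v)=\int(u-v)(\om_v^n-\om_u^n)$. The entropy is $+\infty$ unless $\om_u^n\ll\mu_\bb$. The \emph{log-Mabuchi functional} is $M=M_{\theta_\bb}$. We identify potentials modulo constants with $\cE^1_0=\{E=0\}$.

For $g\in G$ write $g^*\om=\om+\ddc\varphi_g$ with $E(\varphi_g)=0$, and put $g\cdot u=\varphi_g+u\circ g$. The function $h=\log(g^*\mu_\bb/\mu_\bb)$ is smooth on $Y$, and $g^*\theta_\bb=\theta_\bb-\ddc h$. So $\Ent$ and $J_{\theta_\bb}$ both change under $g$ by $\int h\,\om_{g\cdot u}^n$ plus a constant. Hence $M(g\cdot u)-M(u)$ is a character of $G$, independent of $u$. Its differential is the \emph{log-Futaki invariant}. It vanishes exactly when $M$ is $G$-invariant, and in particular when $M$ is bounded below. We say that $M$ is \emph{coercive modulo $G$} if $M(u)\ge\delta\inf_gJ(g\cdot u)-C$ for some $\delta,C>0$.

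We use the following known facts. For (1)--(3) see \cite{BBEGZ,Da,DG} and the summary in \cite[\S1]{BJT}; for (4) see \cite{GZ}; for (5) see \cite{EGZ,BBEGZ,DGG}.

\begin{prop}\label{prop:facts}
\begin{enumerate}
\item If $v$ is smooth and $\om$-psh, then $\frac1{n+1}I(u,v)\le J_{\om_v}(u)-J_{\om_v}(v)\le I(u,v)$. The triangle inequality holds for $I$ up to a dimensional factor. If $\pm\theta\le\Lambda\om$, then $|J_\theta|\le C\Lambda(J+1)$, uniformly on $\mathcal U$.
\item $\cE^1_0$ has a $G$-invariant metric $d_1$ with $I\le Cd_1$, and $u_l\to u$ if and only if $I(u_l,u)\to0$. Both $J_\theta$ and $u\mapsto\om_u^n$ are continuous. The entropy is lower semicontinuous, with compact sublevel sets. Each measure of finite entropy and mass $[\om]^n$ equals $\om_u^n$ for a unique $u\in\cE^1_0$.
\item Any two potentials are joined by a weak geodesic $u_t$, $0\le t\le1$. It is a $d_1$-geodesic depending continuously on its ends, and $E(u_t)$ is affine. If the ends are bounded, it is the largest subgeodesic with these ends, and it is convex and uniformly Lipschitz in $t$. In this case put $t=\tau+\bar\tau$ and $\Omega=\om+\ddc_{x,\tau}u$. Then $\Omega^{n+1}=0$, and $\frac{d^2}{dt^2}E^\theta(u_t)$ is the fibre integral of $\theta\wedge\Omega^n$.
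\item Let $\om_l\to\om$ smoothly, and let $u_l$ be uniformly bounded $\om_l$-psh functions converging to $u$ in capacity, for instance decreasingly or locally uniformly on $X^\circ$. Then their Monge-Amp\`ere measures converge weakly, and the values of $E$, $E^\theta$ and $I$ converge.
\item Let $\eta$ be closed and big with $0\le\eta\le C\om_Y$, and let $f\om_Y^n$ be a probability measure with $\|f\|_{L^p}\le C$, $p>1$. The solution of $(\eta+\ddc u)^n=[\eta]^nf\om_Y^n$ has oscillation bounded in terms of $C$, $p$ and $\om_Y$. If $\eta=\om$ and $f$ is smooth and positive, it is smooth on $X^\circ$.
\end{enumerate}
\end{prop}

Let $\mathcal D$ be the set of bounded $\om$-psh functions whose Monge-Amp\`ere measure has an $L^p$ density for some $p>1$. Fix a smooth convex function $m$ with $m(y)=0$ for $y\le-1$ and $m(y)=y$ for $y\ge1$.

\begin{lem}\label{lem:approx}
Let $\Ent(u)<\infty$. Then $u$ is a $d_1$-limit of functions $u_l\in\mathcal D$ with $\Ent(u_l)\to\Ent(u)$. It is also a $d_1$-limit of smooth $\om$-psh functions which are constant near $Z$.
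\end{lem}

\begin{proof}
If $\om_u^n=f\mu_\bb$, solve $\om_{u_l}^n=c_l\min(f,l)\mu_\bb$ and use Proposition \ref{prop:facts}(2). Approximating these densities in $L^p$ by smooth positive ones, we approximate $u$ in the same way by bounded $w$ which are smooth on $X^\circ$. Finally, for large $K$ the functions $m((1-a)w+a\rho+K)-K$ are smooth, $\om$-psh and constant near $Z$. They tend to $w$ as $a\searrow0$ by Proposition \ref{prop:facts}(4).
\end{proof}

\subsection{Uniform estimates}

The estimates in this subsection follow \cite{CC} and the degenerate versions in \cite{PT,Liu}. We give the proofs because we need uniformity on $\mathcal U$, and a different reference metric in Section \ref{sec:snc}. Let $(u,F)$ be a smooth solution of (\ref{eq:smooth}) with $\pm\theta\le\Lambda\om_\ep$ and entropy at most $H$. Constants may depend on $\Lambda$ and $H$, but not on $\ep$ or on the point of $\mathcal U$.

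\begin{lem}\label{lem:C0}
$\|u\|_{L^\infty}+\|F\|_{L^\infty}\le C$.
\end{lem}

\begin{proof}
As in \cite{Liu}, solve
$$(\om_\ep+\ddc\psi)^n=A^{-1}(\sqrt{1+F^2}-u)\,\om_u^n,\qquad\sup\psi=0,$$
by Yau's theorem \cite{Yau}. The normalizing constant satisfies $1\le A\le C$, by the entropy bound, Young's inequality and the uniform exponential integrability of normalized $C\om_Y$-psh functions. For $\lambda\in(0,1)$,
$$\Delta_u\big(F+\lambda\psi-(\Lambda+1)u\big)\ge n\lambda A^{-1/n}(\sqrt{1+F^2}-u)^{1/n}-C .$$
So $F$ and $-u$ are at most $C_\lambda$ at a maximum point, and $F\le C_\lambda-\lambda\psi$ everywhere. The Monge-Amp\`ere measures of $u$ and $\psi$ are therefore at most $C_\lambda(1-u)e^{-2\lambda\psi}\mu_\ep$. For small $\lambda$ this is bounded in some $L^p$, $p>1$. Proposition \ref{prop:facts}(5) bounds $u$ and $\psi$, and hence $\sup F$.

Next let $(\om_\ep+\ddc\phi)^n$ be a constant multiple of $\mu_\ep$, with $\phi$ uniformly bounded. Then $\Delta_u(F+(\Lambda+1)u-\phi)\le C-C^{-1}e^{-F/n}$, and the minimum principle bounds $\inf F$.
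\end{proof}

\emph{Reference data} consist of a K\"ahler form $\ho$ on $Y$, smooth functions $\psi^\pm\le C$ with $\mu_\ep=e^{\psi^+-\psi^-}\ho^n$, and a function $\hat\rho\le C$ which is smooth or equal to $\rho$. Writing $T=\tr_{\ho}\om_u$ and $\hat\Delta=\Delta_{\ho}$, we require
\begin{gather}
\om_\ep\le C\ho,\qquad\om_\ep+\ddc\hat\rho\ge\ho,\qquad\hat\Delta\psi^+\ge-C,\label{eq:ref1}\\
\Delta_u(\log T+\psi^-)\ge T^{-1}\hat\Delta F-C\tr_u\ho .\label{eq:ref2}
\end{gather}
The \emph{standard data} are $\ho=\om_Y$, $\hat\rho=\rho$ and $\psi^-=\sum_{d_j>0}d_j\log(|s_j|^2+\ep)$. Here $\ddc\psi^\pm\ge-C\om_Y$. Inequality (\ref{eq:ref2}) follows from the Aubin--Yau inequality, because $T^{-1}\tr_{\ho}\gamma\le\tr_u\gamma$ for every form $\gamma\ge0$.

\begin{lem}\label{lem:Lp}
For any reference data and any $p\ge2$ there are $A_p,C_p$ with $\int(e^{A_p\hat\rho+\psi^-}T)^p\om_u^n\le C_p$.
\end{lem}

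\begin{proof}
Fix $A$ so large that $h=F+A(u-\hat\rho)$ satisfies $\Delta_uh\le C-\tr_u\ho$. For large $\lambda\ge p+1$ put $W=e^{-\lambda h+\psi^-}T$. Then
\begin{equation}\label{eq:W}
\Delta_u\log W\ge T^{-1}\hat\Delta F+(\lambda-C)\tr_u\ho-C\lambda .
\end{equation}
We integrate against $W^p\om_u^n$. If $\hat\rho=\rho$, then $W$ vanishes to high order along $Z$, so no boundary terms occur. The left side gives $-pP$, where $P=\int W^p|\nabla\log W|_u^2\,\om_u^n$.

Put $B=-\lambda h+F+\psi^+$, so that $T^{-1}W^p\om_u^n=W^{p-1}e^B\ho^n$. By (\ref{eq:ref1}),
$$(\lambda-1)\hat\Delta F\ge-\hat\Delta B-\lambda AT-C .$$
Since $|\nabla f|^2_{\ho}\le T|\nabla f|_u^2$, we also have
$$-\int W^{p-1}e^B\hat\Delta B\,\ho^n=\int W^{p-1}e^B\big(|\nabla B|^2_{\ho}+(p-1)\langle\nabla B,\nabla\log W\rangle_{\ho}\big)\ho^n\ge-\frac{(p-1)^2}4P .$$
Now $(p-1)^2\le4p(\lambda-1)$ and $T^{-1}\le\tr_u\ho$. Hence for large $\lambda$, (\ref{eq:W}) gives
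$$\int W^p(\tr_u\ho-C_1)\,\om_u^n\le0 .$$
The inequality $T\le(\om_u^n/\ho^n)(\tr_u\ho)^{n-1}$ bounds $W$ on $\{\tr_u\ho\le C_1+1\}$. Therefore $\int W^p\om_u^n\le C_p$.
\end{proof}

\begin{lem}\label{lem:moser}
Suppose that on a coordinate ball $\hat\rho$ and $\psi^\pm$ are uniformly bounded, $\Ric\mu_\ep\ge-C\ho$, $\ho\ge C^{-1}\om_Y$, and $\ho$ is uniformly bi-Lipschitz to a Euclidean domain. Then $T+|\nabla F|_u^2\le C$ on the ball of half the radius.
\end{lem}

\begin{proof}
On the ball $\om_u^n$ and $\ho^n$ are comparable, $T\ge C^{-1}$, $\tr_u\ho\le CT^{n-1}$, and $T$ is bounded in every $L^p$. Put $q=\Delta_uF$, so $|q|\le CT^{n-1}$. Unmarked norms refer to $\om_u$. Since $\Ric\om_u=\Ric\mu_\ep-\ddc F$, Bochner's formula gives
$$e^{-F/2}\Delta_u(e^{F/2}|\nabla F|^2)=|F_{ij}+\tfrac12F_iF_j|^2+|\ddc F|^2+\Ric\mu_\ep(\nabla F,\overline{\nabla F})+2\langle\nabla q,\nabla F\rangle+\tfrac q2|\nabla F|^2 .$$
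By (\ref{eq:ref2}), $\Delta_u(e^{\psi^-}T)\ge-CT|\ddc F|-CT^n$. So $w=e^{F/2}|\nabla F|^2+e^{\psi^-}T$ satisfies
$$\Delta_uw\ge2e^{F/2}\langle\nabla q,\nabla F\rangle-CT^{2n}w .$$
Multiply by $\zeta^2w^{r-1}$, where $\zeta$ is a cutoff function and $r\ge2$, and integrate by parts, moving the derivative off $q$. Using $|\nabla F|^2\le Cw$ and $w\ge C^{-1}$, we get
$$\int|\nabla(\zeta w^{r/2})|^2\,\ho^n\le Cr^2\int T^{2n}(\zeta^2+|\nabla\zeta|^2_{\ho})w^r\,\ho^n .$$
Fix $\frac{2n}{n+1}<\sigma<2$ and $2<s<\sigma^*=\frac{2n\sigma}{2n-\sigma}$. H\"older's inequality on both sides and the $L^\sigma$ Sobolev inequality of $\ho$ give
$$\|\zeta w^{r/2}\|_{L^{\sigma^*}}\le Cr\,\|(\zeta+|\nabla\zeta|_{\ho})w^{r/2}\|_{L^s}.$$
Moser iteration, with the usual interpolation, bounds $\sup w$ on a smaller ball by a local $L^1$ norm of $w$. This norm is bounded, since testing $\Delta_uF=q$ against $\zeta^2F$ bounds $\int\zeta^2|\nabla F|^2\om_u^n$.
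\end{proof}

\begin{prop}\label{prop:est}
For every compact $K\subset X^\circ$ and every $r$,
\begin{equation}\label{eq:est}
\|u\|_{L^\infty}+\|F\|_{L^\infty}\le C,\qquad\om_u\ge C_K^{-1}\om_Y\ \text{on }K,\qquad\|u\|_{C^r(K)}\le C_{K,r},
\end{equation}
where $C_{K,r}$ also depends on bounds for the derivatives of $\theta$. For fixed $\ep$ the same holds with $K=Y$. If $\ep_l\to0$ and $\theta_l\to\theta$ smoothly, then corresponding solutions subconverge in $C^\infty_{\rm loc}(X^\circ)$ to a $\theta$-solution, and their entropies converge to its entropy.
\end{prop}

\begin{proof}
Apply the three lemmas with the standard data. Locally on $X^\circ$, $\om_u$ is uniformly equivalent to $\om_Y$ and $F$ is uniformly Lipschitz. The Evans--Krylov estimate for a H\"older right side \cite{Wa} and Schauder theory give (\ref{eq:est}). For fixed $\ep$ use $\ho=\om_\ep$ and $\hat\rho=\psi^-=0$. The last statement follows from (\ref{eq:est}) and the $L^p$ bound on $\mu_\ep$.
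\end{proof}

\subsection{Solutions are minimizers}

Let $\theta$ be allowed and put $\gamma=\Lambda\om-\theta\ge0$. Let $K\in\mathbb R$, and let $a\in[0,1]$ be so small that $d_j+ar_j<1$ for all $j$.

\begin{defn}[Truncated log-Mabuchi functional]
For bounded $\om$-psh $u$ put
$$y=\log\frac{\om_u^n}{\mu_\bb}+\Lambda u+a(\rho-u)+K,\qquad S(u)=\int m(y)\,\om_u^n,$$
with $S(u)=+\infty$ unless $\om_u^n\ll\mu_\bb$, and define
$$N_{a,K}(u)=S(u)-\int(\Lambda u+K)\,\om_u^n-J_\theta(u).$$
\end{defn}

Since $\int u\,\om_u^n=(n+1)E-E^\om$, we have
\begin{equation}\label{eq:N}
N_{a,K}=S+E^\gamma+\big(\bar\theta-(n+1)\Lambda\big)E-K[\om]^n .
\end{equation}
On $\mathcal D$ we have $N_{a,K}\to N_{0,K}$ as $a\to0$, and $N_{0,K}\searrow M_\theta$ as $K\to\infty$. Moreover $S(u)=\int\Phi(\om_u^n/\sigma)\,\sigma$, where $\sigma=e^{-a\rho-(\Lambda-a)u-K}\mu_\bb$ and $\Phi(x)=x\,m(\log x)$ is nonnegative, convex and superlinear. So $S$ is lower semicontinuous under weak convergence of the pair of measures $(\om_u^n,\sigma)$ \cite[Theorem 2.34]{AFP}.

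Truncating the entropy is a device of Berman--Berndtsson \cite{BB}, and Step 1 below follows Chen--Li--P\u{a}un \cite{CLP}. Convexity of the Mabuchi functional in degenerate settings is proved in \cite{DL,PTT}. The purpose of our term $a\rho$ is that $m(y)$ has \emph{compact support in $X^\circ$} when $u$ is regular and $a>0$.

For a smooth path of K\"ahler potentials put $\nu_t=\om_{u_t}^n$, $\xi=-g^{i\bar j}\dot u_{\bar j}\partial_i$, $v=\partial_\tau+\xi$ and $c=\ddot u-|\nabla\dot u|^2=\Omega(v,\bar v)$. For a function $Q(t,x)$ and a closed form $\gamma'$ on $Y$ we have the standard formulas
\begin{gather}
\frac{d^2}{dt^2}\int Q\,\nu_t=\int\big(\ddc Q(v,\bar v)+c\Delta Q\big)\nu_t,\qquad\frac{d^2}{dt^2}E^{\gamma'}=\int\big(\gamma'(v,\bar v)+c\tr\gamma'\big)\nu_t,\label{eq:second}\\
\ddc\log\det(g_{i\bar j})(v,\bar v)=|\bar\partial\xi|^2+\Delta c .\label{eq:schum}
\end{gather}
The first two are the fibre integrals of $\ddc Q\wedge\Omega^n$ and $\gamma'\wedge\Omega^n$. The third is a pointwise computation in normal coordinates; see \cite{Sch,CLP}.

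\begin{prop}\label{prop:convex}
If $u_t$ is the geodesic joining $u_0,u_1\in\mathcal D$, then
$$N_{a,K}(u_t)\le(1-t)N_{a,K}(u_0)+tN_{a,K}(u_1).$$
\end{prop}

\begin{proof}
By (\ref{eq:N}) it suffices to treat $S+E^\gamma$.

\emph{Step 1: smooth ends in the class of $\om_\ep$.} In this step all functionals refer to $\om_\ep$, and $\gamma_\ep=\Lambda\om_\ep-\theta$. Let $u_0,u_1$ be smooth K\"ahler potentials. For $\kappa>0$ they are joined by a smooth path with $c\,\nu_t=\kappa\,\om_\ep^n$. Its $C^1$ norm and its form $\Omega$ are bounded independently of $\kappa$, and it converges uniformly to the geodesic as $\kappa\to0$ \cite{Chen,Bl}.

Define $S_\delta$, and $y$ in this step, by replacing each $|s_j|^2$ by $|s_j|^2+\delta$ in the measure $e^{-a\rho}\mu_\bb$. Call the resulting volume form $\mu'_\delta$. Put
$$\Theta_{j,\delta}=\Theta_j+\ddc\log(|s_j|^2+\delta),\qquad\Xi=\sum_{d_j<0}|d_j|\Theta_{j,\delta},\qquad k_\delta=\sum_j\frac\delta{|s_j|^2+\delta}.$$
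Then $\Theta_{j,\delta}\ge-Ck_\delta\om_Y$, and $k_\delta\to0$ in $L^1$. By (\ref{eq:rho}) and $\theta\le\theta_\bb$,
$$\Ric\mu'_\delta\ge\theta-a\om+\sum_j(d_j+ar_j)\Theta_{j,\delta}\ge\theta-a\om_\ep-\Xi-Ck_\delta\om_Y .$$
For large $C$ the form $\Gamma=\gamma_\ep+\Xi+Ck_\delta\om_Y$ is nonnegative. Since $\ddc u(v,\bar v)=c-\om_\ep(v,\bar v)$, (\ref{eq:schum}) gives $\ddc y(v,\bar v)\ge\Delta c-\Gamma(v,\bar v)$. Now use (\ref{eq:second}), $0\le m'\le1$, $m''\ge0$ and the bound on $\Omega$:
$$\frac{d^2}{dt^2}\big(S_\delta+E^{\gamma_\ep+\Xi}\big)\ge\int\big(m'(y)\Delta c+c\Delta m(y)\big)\nu_t-C'\|k_\delta\|_{L^1},$$
with $C'$ independent of $\kappa$ and $\delta$. Put $f=\log(\nu_t/\om_\ep^n)$, so that $c=\kappa e^{-f}$. After integration by parts the integral equals
$$\kappa\int(m'+m'')(y)\langle\nabla y,\nabla f\rangle\,\om_\ep^n\ge-\frac\kappa4\int(m'+m'')(y)\,|\nabla(y-f)|^2\,\om_\ep^n .$$
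The function $y-f$ is bounded in $C^1$ independently of $\kappa$. On $\{y\ge-1\}$ the function $f$ is therefore bounded below. As the metric is bounded above, it is also bounded below there. So the last expression is at least $-C_\delta\kappa$.

Along the path $|E^\Xi|\le\|u_t\|_{L^\infty}\big(n[\Xi][\om_\ep]^{n-1}+C'\|k_\delta\|_{L^1}\big)$. The divisors in $\Xi$ are exceptional, so $[\Xi][\om]^{n-1}=0$ and $[\Xi][\om_\ep]^{n-1}\le C\ep$. Let $\kappa\to0$ and then $\delta\to0$, using lower semicontinuity at time $t$ and dominated convergence at the ends. For $L_\ep=S+E^{\gamma_\ep}$ we obtain, along the geodesic,
\begin{equation}\label{eq:almost}
L_\ep(u_t)\le(1-t)L_\ep(u_0)+tL_\ep(u_1)+C\ep\max_i\|u_i\|_{L^\infty},
\end{equation}
with $C$ independent of $\ep$ and of the ends.

\emph{Step 2: ends in $\mathcal D$.} For $i=0,1$ let $w_{i,\ep}$ be the bounded solution of $(\om_\ep+\ddc w)^n=e^{w-u_i}\om_{u_i}^n$. By the comparison principle and uniqueness, $w_{i,\ep}\searrow u_i$ as $\ep\searrow0$. Ko\l odziej's stability theorem \cite{Ko} gives smooth $\om_\ep$-K\"ahler potentials $u_{i,\ep}$ with $w_{i,\ep}\le u_{i,\ep}\le w_{i,\ep}+\ep$, whose Monge-Amp\`ere densities converge in $L^p$ to that of $u_i$. Uniform integrability then gives $S(u_{i,\ep})\to S(u_i)$.

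The corresponding geodesics satisfy $u_t\le u_{t,\ep}\le w_{t,\ep}+\ep$, and $w_{t,\ep}\searrow u_t$ by maximality. So $u_{t,\ep}\to u_t$ in capacity. Proposition \ref{prop:facts}(4) and the lower semicontinuity of $S$ allow us to pass to the limit in (\ref{eq:almost}).
\end{proof}

Take $a=0$, let $K\to\infty$ and apply Lemma \ref{lem:approx}. This gives:

\begin{cor}\label{cor:convex}
For allowed $\theta$, the functional $M_\theta$ is convex along geodesics in $\cE^1$.
\end{cor}

The functional $J$ is convex too, by Proposition \ref{prop:facts}(3). Next we differentiate at a regular point; compare \cite{DL}.

\begin{lem}\label{lem:slope}
Let $u_t$ be the geodesic from a regular $u_0$ to $u_1\in\mathcal D$. Put $w_t=(u_t-u_0)/t$ and $\dot u=\lim_{t\searrow0}w_t$. For every bounded Borel function $h$ and every smooth closed $(1,1)$-form $\gamma'$ on $Y$,
$$\lim_{t\searrow0}\int hw_t\,\nu_t=\int h\dot u\,\nu_0,\qquad\frac d{dt}\Big|_{0^+}E(u_t)=\int\dot u\,\nu_0,\qquad\frac d{dt}\Big|_{0^+}E^{\gamma'}(u_t)=\int\dot u\,\tr_{u_0}\gamma'\,\nu_0 .$$
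\end{lem}

\begin{proof}
The functions $w_t$ are uniformly bounded and converge pointwise. By Corollary \ref{cor:convex}, $\Ent(u_t)$ is bounded. So the densities $\nu_t/\mu_\bb$ are uniformly integrable, and they converge weakly in $L^1(\mu_\bb)$ to $\nu_0/\mu_\bb$. Egorov's theorem gives the first formula. The second follows, because $(E(u_t)-E(u_0))/t$ lies between $\int w_t\nu_t$ and $\int w_t\nu_0$. With $\phi=u_t-u_0$ we also get
$$I_t:=\sum_{i=0}^{n-1}\int d\phi\wedge d^c\phi\wedge\om_{u_t}^i\wedge\om_{u_0}^{n-1-i}=t\int w_t(\nu_0-\nu_t)=o(t).$$

The difference quotient of $E^{\gamma'}$ is $\sum_i\int w_t\,\gamma'\wedge\om_{u_t}^i\wedge\om_{u_0}^{n-1-i}$. Take $\zeta\in C^\infty_c(X^\circ)$ with $0\le\zeta\le1$ and $\zeta=1$ on $\{\rho\ge-L\}$. By the Chern--Levine--Nirenberg inequality, inserting $\zeta$ changes these integrals by $O(1/L)$, uniformly in $t$. For $R=\om_{u_t}^i\wedge\om_{u_0}^{n-2-i}$ we have
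$$\int\zeta w_t\,(\om_{u_t}-\om_{u_0})\wedge\gamma'\wedge R=-\frac1t\int\zeta\,d\phi\wedge d^c\phi\wedge\gamma'\wedge R-\int w_t\,d\zeta\wedge d^c\phi\wedge\gamma'\wedge R .$$
On the support of $\zeta$ we have $\pm\gamma'\le C\om_{u_0}$. By Cauchy--Schwarz the right side is $O(I_t/t+I_t^{1/2})$, which tends to $0$. So each factor $\om_{u_t}$ may be replaced by $\om_{u_0}$. Let $t\to0$ and then $L\to\infty$.
\end{proof}

\begin{prop}\label{prop:min}
For allowed $\theta$, every $\theta$-solution minimizes $M_\theta$ on $\cE^1$.
\end{prop}

\begin{proof}
Let $u_0$ be the solution. By Lemma \ref{lem:approx} it suffices to compare it with $u_1\in\mathcal D$. Take $a>0$ and $K\ge2+\sup|F+\Lambda u_0|$. Write $y_t$ for the function $y$ along the geodesic, and put $q=m+m'$. We have
$$m(y_t)\ge m(y_0)+m'(y_0)\Big(\log\frac{\nu_t}{\nu_0}+(\Lambda-a)(u_t-u_0)\Big),\qquad\nu_t\log\frac{\nu_t}{\nu_0}\ge\nu_t-\nu_0 .$$
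Therefore
$$S(u_t)-S(u_0)\ge\int q(y_0)(\nu_t-\nu_0)+(\Lambda-a)\int m'(y_0)(u_t-u_0)\,\nu_t .$$
Since $q(y_0)\in C^\infty_c(X^\circ)$, the first integral is the increment of $E^{\gamma'}$ for the smooth form $\gamma'=\ddc q(y_0)$. Proposition \ref{prop:convex}, (\ref{eq:N}) and Lemma \ref{lem:slope} give
\begin{gather*}
N_{a,K}(u_1)-N_{a,K}(u_0)\ge\int\dot u\,R_a\,\nu_0,\\
R_a=\Delta_{u_0}q(y_0)+(\Lambda-a)m'(y_0)+\tr_{u_0}\gamma+\bar\theta-(n+1)\Lambda .
\end{gather*}
As $a\to0$ we have $m'(y_0)\to1$ boundedly. By Lemma \ref{lem:stokes}(2) and (\ref{eq:sol}),
$$\Delta_{u_0}q(y_0)\longrightarrow\Delta_{u_0}(F+\Lambda u_0)=-\tr_{u_0}\gamma-\bar\theta+n\Lambda\qquad\text{in }L^1(\nu_0).$$
So $R_a\to0$ in $L^1(\nu_0)$. As $\dot u$ is bounded, $N_{0,K}(u_1)\ge N_{0,K}(u_0)$. Now let $K\to\infty$.
\end{proof}

\subsection{Existence, and regularity of minimizers}

\begin{prop}\label{prop:exist}
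Let $\theta$ be allowed, and suppose $M_\theta\ge\delta J-C$ for some $\delta>0$. Then for all small $\ep$ the equation $\star_{\ep,1}$ has a solution, with entropy bounded independently of $\ep$. In particular a $\theta$-solution exists.
\end{prop}

\begin{proof}
For $t\in[0,1]$ the form $\theta_t=t\theta-(1-t)\Lambda\om$ is allowed, and
$$M_{\theta_t}=tM_\theta+(1-t)(\Ent+\Lambda J)\ge\min(\delta,\Lambda)J-C .$$
By Proposition \ref{prop:min}, a $\theta_t$-solution satisfies $M_{\theta_t}(u)\le\Ent(0)$. So $J(u)$, and then $\Ent(u)$, is bounded independently of $t$. For $t\le0$ a solution of $\star_{\ep,t}$ has $F=(1+t)\Lambda u+\text{const}$, and Jensen's inequality gives $F\le C$. Choose $H$ strictly larger than both of these entropy bounds.

For small $\ep$ no solution of $\star_{\ep,t}$, $t\in[-1,1]$, has entropy exactly $H$. Otherwise Proposition \ref{prop:est} would produce a $\theta_t$-solution of entropy $H$ with $t\in[0,1]$.

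Fix such an $\ep$, and let $\mathcal B=C^{3,1/2}(Y)/\mathbb R$. Normalize $F\in\mathcal B$ by $\int e^F\mu_\ep=[\om_\ep]^n$. Solve $\om_u^n=e^F\mu_\ep$, and define $\mathcal K_t(F)\in\mathcal B$ by
$$\Delta_u\mathcal K_t(F)=\tr_u\theta_{\ep,t}-\bar\theta_{\ep,t}.$$
By Yau's theorem and Schauder theory, $\mathcal K$ is continuous in $(t,F)$ and maps bounded sets to bounded subsets of $C^{5,1/2}/\mathbb R$. Hence it is compact. Its fixed points are the smooth solutions of $\star_{\ep,t}$, and $\mathcal K_{-1}=0$. By Proposition \ref{prop:est}, the fixed points of entropy at most $H$ have norm less than some $R_\ep$. So no fixed point lies on the boundary of the bounded open set
$$\Big\{F\in\mathcal B:\ \|F\|<R_\ep,\ \int Fe^F\mu_\ep<H\Big\},$$
which contains $0$. The Leray--Schauder degree of $\mathrm{id}-\mathcal K_1$ on this set is therefore $1$, and $\mathcal K_1$ has a fixed point in it.
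\end{proof}

The perturbation in the next proof is taken from \cite{BDL,CC}.

\begin{prop}\label{prop:reg}
Let $\theta$ be allowed, and let $u$ minimize $M_\theta$, with $\sup u=0$. Then $u$ is the $C^\infty_{\rm loc}(X^\circ)$ limit of solutions of (\ref{eq:smooth}) with data $\ep_l\to0$ and $\theta_l\to\theta$, where $\pm\theta_l\le(\Lambda+1)\om$ and the entropies tend to $\Ent(u)$. Hence $u$ is a $\theta$-solution. It satisfies (\ref{eq:est}), uniformly on $\mathcal U$, with constants depending on $\Lambda$ and on bounds for $\Ent(u)$ and the derivatives of $\theta$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:approx} choose smooth $\om$-psh functions $v_l\to u$, constant near $Z$. Then $\om_{v_l}\le C_l\om$. Choose $\lambda_l\in(0,1)$ so small that $\lambda_l\om_{v_l}\le\om$ and $\lambda_l\om_{v_l}\to0$ smoothly. The form $\theta_l=\theta-\lambda_l\om_{v_l}$ is allowed, and $M_{\theta_l}=M_\theta+\lambda_lJ_{\om_{v_l}}$ satisfies the hypothesis of Proposition \ref{prop:exist}. Let $w_l$ be the $\theta_l$-solution obtained there.

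The function $w_l$ minimizes $M_{\theta_l}$, while $u$ minimizes $M_\theta$. Comparing the two and using Proposition \ref{prop:facts}(1), we get
$$I(w_l,v_l)\le(n+1)I(u,v_l),\qquad0\le M_\theta(w_l)-M_\theta(u)\le I(u,v_l).$$
Thus $w_l\to u$ and $\Ent(w_l)\to\Ent(u)$. Each $w_l$ is a limit of solutions of (\ref{eq:smooth}) with converging entropies. A diagonal sequence and Proposition \ref{prop:est} finish the proof.
\end{proof}

Propositions \ref{prop:min} and \ref{prop:reg} prove part (1) of Theorem \ref{thm:var}.

\section{Uniqueness and Coercivity}

\begin{prop}\label{prop:unique}
If $u_0,u_1$ are $\theta_\bb$-solutions, then $g^*\om_{u_1}=\om_{u_0}$ for some $g\in G$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:min} and Corollary \ref{cor:convex}, the geodesic $u_t$ consists of minimizers of $M$, and their entropies are bounded. By Proposition \ref{prop:reg} they are $\theta_\bb$-solutions and satisfy (\ref{eq:est}) uniformly in $t$.

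\emph{Step 1: the geodesic is smooth on $[0,1]\times X^\circ$.} The metrics $\om_{u_t}$ and $\om_{u_s}$ have the same constant scalar curvature. Integrating the linearized scalar curvature along the affine segment between them shows that $u_t-u_s$ solves a homogeneous linear elliptic equation of order four. Its ellipticity and its coefficients are uniformly controlled on compact subsets of $X^\circ$. Interior estimates give
$$\|u_t-u_s\|_{C^r(K)}\le C\|u_t-u_s\|_{L^\infty}\le C_{K,r}|t-s| .$$
So the spatial entries of $\Omega$ are continuous, the mixed entries are locally bounded, and $\ddot u$ is a measure. The determinant is affine in $\ddot u$, so mollification shows that $\Omega^{n+1}=0$ reads $\ddot u=|\nabla\dot u|^2$ in the sense of distributions. Differentiating this equation bounds all derivatives of $u$ locally, by induction on the number of $t$-derivatives.

\emph{Step 2: $\xi$ is holomorphic and independent of $t$.} Take $\theta=\theta_\bb$, $a>0$ and $K$ large. Then $m(y)$ is smooth with compact support in $[0,1]\times X^\circ$. Since $c=0$, (\ref{eq:second}), (\ref{eq:schum}) and (\ref{eq:rho}) give
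$$\frac{d^2}{dt^2}S(u_t)\ge\int m'(y)\big(|\bar\partial\xi|^2-\gamma(v,\bar v)\big)\nu_t .$$
By Proposition \ref{prop:facts}(3), $\frac{d^2}{dt^2}E^\gamma(u_t)\ge\int_{X^\circ}\gamma(v,\bar v)\nu_t$. Hence, as distributions,
$$\frac{d^2}{dt^2}N_{a,K}(u_t)\ge\int m'(y)|\bar\partial\xi|^2\nu_t .$$
As $a\to0$, $N_{a,K}(u_t)$ tends uniformly to the constant $M(u_t)$, and $m'(y)\to1$. Fatou's lemma gives $\bar\partial\xi=0$ on $X^\circ$. Next, as in \cite{Bern}, differentiate $g_{i\bar j}\xi^i=-\dot u_{\bar j}$ in $t$ and use $\ddot u=-\xi^i\dot u_i$. This gives $g_{i\bar j}\dot\xi^i=\dot u_i\,\partial_{\bar j}\xi^i=0$.

\emph{Step 3: $\xi$ generates a subgroup of $G$.} The measure $\om_Y\wedge\Omega^n$ has locally finite mass, and $\nu_t\ge C^{-1}\mu_\bb$. Therefore $\int|\xi|^2_{\om_Y}\mu_\bb<\infty$. Near a general point of $D_i$ the measure $\mu_\bb$ dominates a smooth volume form, so $\xi$ is $L^2$ and extends holomorphically there. By Hartogs' theorem and normality, $\xi$ extends to $X$.

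Let $g_t$ be the flow of $\operatorname{Re}\xi$. On $X^\circ$ we have $\mathcal L_{\operatorname{Re}\xi}\,\om_{u_t}=-\ddc\dot u$. The points whose trajectories stay in $X^\circ$ for $t\in[0,1]$ form an open set of full measure, and on this set $g_t^*\om_{u_t}=\om_{u_0}$. Hence $g_t^*\mu_\bb/\mu_\bb$ is bounded above and below. Since $D_\bb$ is the polar divisor of $\mu_\bb$ on $X_{\rm reg}$, each $g_t$ preserves $D_\bb$. So $g_1\in G$.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:var}]
Only (3) remains, and we use the argument of Darvas--Rubinstein \cite{DR}. If $M$ is coercive modulo $G$, it is $G$-invariant and has a minimizing sequence with bounded $J$, hence with bounded entropy. A limit of this sequence is a minimizer, and (1) applies.

Conversely let $u_*\in\cE^1_0$ be a solution. Then $M$ is bounded below, hence $G$-invariant. Put $d_G(u)=\inf_gd_1(g\cdot u,u_*)$. If coercivity fails, there are $u_l$ with $d_G(u_l)\to\infty$ and $M(u_l)-M(u_*)=o(d_G(u_l))$. After moving $u_l$ by $G$ we may assume $d_1(u_l,u_*)\le d_G(u_l)+\frac12$. Let $v_l$ be the point at distance $1$ from $u_*$ on the geodesic to $u_l$. The triangle inequality gives $d_G(v_l)\ge\frac12$, and convexity gives $M(v_l)\to M(u_*)$. The entropies of $v_l$ are bounded, so a subsequence converges to a minimizer $v$ with $d_G(v)\ge\frac12$. This contradicts (1) and (2).
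\end{proof}

\section{Deforming the Cone Angles and the K\"ahler Class}

Let $u_*$ be the given solution for $(\bb,\alpha)$, and put $R=J(u_*)+1$. For $(\bb',\alpha')\in\mathcal U$ write $\om'$, $M'$ and $J'$ for the corresponding form and functionals.

\begin{lem}\label{lem:lagrange}
For each $(\bb',\alpha')\in\mathcal U$ there are $\lambda\ge0$ and a minimizer $u$ of $M'+\lambda J'$ such that either $\lambda=0$ or $J'(u)=R$. Both $\lambda$ and the entropy of $u$ are bounded uniformly on $\mathcal U$.
\end{lem}

\begin{proof}
For $r\ge0$ let $p(r)=\inf\{M'(w):J'(w)\le r\}$. By Proposition \ref{prop:facts} the infimum is attained, and $-C(1+r)\le p(r)\le M'(0)\le C$. The function $p$ is nonincreasing. It is convex, because $M'$ and $J'$ are convex along geodesics. Let $-\lambda$ be a subgradient of $p$ at $R$, and let $u$ attain $p(R)$. Then $0\le\lambda\le(p(0)-p(R))/R\le C$. For every $w$,
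$$M'(w)+\lambda J'(w)\ge p(J'(w))+\lambda J'(w)\ge p(R)+\lambda R\ge M'(u)+\lambda J'(u).$$
Taking $w=u$ gives $\lambda(J'(u)-R)=0$. The entropy is bounded because $M'(u)\le C$ and $J'(u)\le R$.
\end{proof}

The functional $M'+\lambda J'$ belongs to the allowed form $\theta_{\bb'}-\lambda\om'$. By Proposition \ref{prop:reg}, the function $u$ is a solution for this form and satisfies (\ref{eq:est}) uniformly on $\mathcal U$.

\begin{proof}[\bfseries Proof of Theorem \ref{thm:open}]
If (1) holds, then $M'$ is bounded below by Proposition \ref{prop:min}, and (2) follows.

For the converse it suffices to show that $\lambda=0$ in Lemma \ref{lem:lagrange} whenever $(\bb',\alpha')$ satisfies (2) and is close to $(\bb,\alpha)$. Suppose not. Then there are $(\bb_l,\alpha_l)\to(\bb,\alpha)$ with $G$-invariant functionals $M_l$, and minimizers $u_l$ of $M_l+\lambda_lJ_l$ with $\lambda_l>0$. The invariance of $M_l$ forces
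$$R=J_l(u_l)\le J_l(g\cdot u_l)\qquad\text{for all }g\in G .$$
Pass to a subsequence along which $\lambda_l\to\lambda$, and $u_l$ converges boundedly and in $C^\infty_{\rm loc}(X^\circ)$ to a $(\theta_\bb-\lambda\om)$-solution $u$. Since $G$ preserves $X^\circ$, Proposition \ref{prop:facts}(4) gives
$$R=J(u)\le J(g\cdot u)\qquad\text{for all }g\in G .$$
If $\lambda=0$, then $u_*$ lies in the $G$-orbit of $u$ by Proposition \ref{prop:unique}, so $R\le J(u_*)$. If $\lambda>0$, then $u$ minimizes $M+\lambda J$ and $u_*$ minimizes $M$, so again $R=J(u)\le J(u_*)$. Both contradict the choice of $R$.

The solutions just found satisfy (\ref{eq:est}) uniformly. Along any sequence of data tending to $(\bb,\alpha)$ they subconverge to a $\theta_\bb$-solution. By Proposition \ref{prop:unique}, after pulling back by one element of $G$ the metrics subconverge to $\om_{u_*}$. So the $C^\infty_{\rm loc}(X^\circ)$ distance from $\om_{u_*}$ to the set of solutions for $(\bb',\alpha')$ tends to zero. The last assertion is Remark \ref{rmk:KE}.
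\end{proof}

\begin{rmk}
For fixed $\alpha$ the functional $M$ is affine in $\bb$. By Theorem \ref{thm:var}(3), the admissible $\bb\in(0,1)^k$ for which $\alpha$ contains a weak conical cscK metric form a convex set. By Theorem \ref{thm:open} this set is relatively open in the affine space on which $K_X+D_\bb$ is $\mathbb R$-Cartier and the log-Futaki invariant vanishes.
\end{rmk}

\section{The Case of a Simple Normal Crossing Divisor}\label{sec:snc}

Let $X$ be smooth and let $\sum_iD_i$ have simple normal crossings. We take $Y=X$, so that $d_i=1-\beta_i$. Guenancia--P\u{a}un \cite{GP} construct K\"ahler forms $\ho_\ep=\om+\ddc\phi_\ep$ and smooth functions $\Psi_\ep$ with the following properties, all uniform in $\ep$.
\begin{itemize}
\item In coordinates where $D_i=\{z_i=0\}$ for $i\le r$, the form $\ho_\ep$ is quasi-isometric to
\begin{equation}\label{eq:model}
\sum_{i\le r}(|z_i|^2+\ep)^{\beta_i-1}\sqrt{-1}\,dz_i\wedge d\bar z_i+\sum_{i>r}\sqrt{-1}\,dz_i\wedge d\bar z_i .
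\end{equation}
\item The functions $\phi_\ep$, $\Psi_\ep$ and $f_\ep=\log(\mu_\ep/\ho_\ep^n)$ are bounded.
\item The form $\Gamma_\ep=C\ho_\ep+\ddc\Psi_\ep$ is nonnegative, $\ddc f_\ep\ge-\Gamma_\ep$, and the curvature of $\ho_\ep$ is at least $-\Gamma_\ep\otimes\mathrm{Id}$ in the sense of Griffiths.
\end{itemize}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:snc}]
By Propositions \ref{prop:min} and \ref{prop:reg}, the given metric is a limit of solutions of (\ref{eq:smooth}) with bounded entropy. We claim that
$$\ho=\ho_\ep,\qquad\hat\rho=\phi_\ep,\qquad\psi^-=2\Psi_\ep,\qquad\psi^+=f_\ep+2\Psi_\ep$$
are reference data. Conditions (\ref{eq:ref1}) follow from the list above. Let $\lambda_i$ be the eigenvalues of $\om_u$ with respect to $\ho$. The Aubin--Yau--Siu inequality reads
$$\Delta_u\log T\ge\frac1T\Big(\hat\Delta(F+f_\ep)+\sum_{i<j}\Big(\frac{\lambda_i}{\lambda_j}+\frac{\lambda_j}{\lambda_i}-2\Big)\hat R_{i\bar ij\bar j}\Big).$$
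Since $\hat R_{i\bar ij\bar j}\ge-\min\big((\Gamma_\ep)_{i\bar i},(\Gamma_\ep)_{j\bar j}\big)$, the right side is at least $T^{-1}\hat\Delta F-2\tr_u\Gamma_\ep$. This is (\ref{eq:ref2}).

The functions $\hat\rho$ and $\psi^\pm$ are now bounded on all of $X$. We have $\Ric\mu_\ep\ge-C\ho$ because all $d_i\ge0$. The substitution $z_i\mapsto(|z_i|^2+\ep)^{(\beta_i-1)/2}z_i$, $i\le r$, makes (\ref{eq:model}) uniformly bi-Lipschitz to the Euclidean metric. So Lemma \ref{lem:moser} applies on a fixed finite cover of $X$ and gives $T\le C$. The volume forms of $\om_u$ and $\ho_\ep$ are comparable, so $C^{-1}\ho_\ep\le\om_u\le C\ho_\ep$. Letting $\ep\to0$ proves the theorem.
\end{proof}

\end{document}
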